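# Chaotic traveling rolls with prescribed reversals in Rayleigh-Bénard convection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two-dimensional (2D) Rayleigh-Bénard convection between *free-slip* conducting plates, using the untruncated Boussinesq equations. For every Prandtl number, every aspect ratio and all sufficiently large Rayleigh numbers, we prove that there are rolls which follow an arbitrary prescribed sequence of left shifts, right shifts and pauses. The rolls keep their shape to any given accuracy for all time, and the fluid has no net horizontal momentum. Every sequence of flow reversals is realized in this way. The motion is caused by two resonant triads that share the roll mode. The rolls are weak and stacked in many layers, and we do not claim that they are stable.

---

A fluid layer heated from below is a standard setting for the study of patterns and their transition to chaos. Its parameters are the Prandtl number $P$, the aspect ratio $\Gamma$ and the reduced Rayleigh number $r=R/R_c$. In a periodic layer the rolls are free to move sideways. Zienicke et al. [1] computed nonchaotic traveling waves in 2D. Paul et al. [2] found chaotic traveling rolls in simulations at $P=6.8$, $\Gamma=2\sqrt2$ and $770<r<890$, and pointed out that a shift by half a wavelength reverses the flow. Later simulations traced these shifts to an attractor-merging crisis [3]. Reversals of zonal flow [4] and periodic orbits [5] have also been computed.

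Rigorous results address other questions. Chaos has been proved for convection with specially designed heat sources [6]. Computer-assisted proofs exist for the Kuramoto-Sivashinsky equation [7] and for Kolmogorov flow [8], in symmetry classes that exclude translation. The general theory of chaotic drift [9] takes the chaotic dynamics of the shape as a hypothesis. We know of no proof that convection rolls can travel chaotically.

Here we give such a proof for all $P$, all $\Gamma$ and a half-line of values of $r$. We also show that the order of the shifts can be chosen freely.

The fluid occupies $0<z<1$ and has period $\Gamma$ in $x$. We use thermal diffusion units and write $\vartheta=\sqrt{RP}\,\theta$, where $\theta$ is the temperature perturbation. The field $U=(\mathbf u,\vartheta)$ satisfies $\nabla\cdot\mathbf u=0$ and

$$
\begin{aligned}
\partial_t\mathbf u+(\mathbf u\cdot\nabla)\mathbf u&=-\nabla\varpi+\sqrt{RP}\,\vartheta\,\hat{\mathbf z}+P\nabla^2\mathbf u,\\
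\partial_t\vartheta+(\mathbf u\cdot\nabla)\vartheta&=\sqrt{RP}\,u_z+\nabla^2\vartheta ,
\end{aligned}\tag{1}
$$

with $\partial_zu_x=u_z=\vartheta=0$ on the plates. We require $\int u_x=0$, which excludes Galilean drift, and write $\mathbf u=(-\psi_z,\psi_x)$.

**Theorem.** *Let $P,\Gamma,\eta>0$. There is $r_0$ such that for every $r\ge r_0$ there are a time $T>0$ and a nonzero roll pattern $U_0$,*

$$\psi_0\propto\sin kx\,\sin N\pi z,\qquad \vartheta_0\propto\cos kx\,\sin N\pi z,$$

*with the following property. For every sequence $(\sigma_j)\in[-1,1]^{\mathbb Z}$ there are a smooth solution $U$ of (1) on $t\in\mathbb R$, a continuous position $\xi(t)$, and times $T_j$ with $|T_{j+1}-T_j-T|\le\eta T$, such that*

$$|U(x,z,t)-U_0(x-\xi(t),z)|\le\eta\sup|U_0|\quad\text{everywhere},\tag{2}$$

$$\Big|\xi(t)-\xi(T_j)-\sigma_j\frac\pi k\,\frac{t-T_j}{T_{j+1}-T_j}\Big|\le\eta\frac\pi k\quad\text{for }T_j\le t\le T_{j+1}.\tag{3}$$

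*As $r\to\infty$, $k\asymp N\asymp r^{1/4}$ and $T\asymp r^{-1/2}$.*

The method is as follows. We select five neutral modes that form two triads. We reduce their amplitude equations to three variables, one of which is the speed of the rolls, and construct bursts of this speed with prescribed signs. We then control all other Fourier modes by a small-divisor estimate.

Drift in resonant triads has been studied in [10,11]. Resonant clusters and triple zero eigenvalues have been used to find chaotic behavior in other partial differential equations [12,13]. Below, $c$ and $C$ are positive constants that may change from line to line.

We begin with a rescaling. For $\kappa$ near 1, let $\ell=(R/\kappa^2)^{1/4}$. The substitution $U=\ell\,\tilde U(\ell x,\ell z,\ell^2t)$ replaces $R$ by $\kappa^2$. We seek rescaled solutions of zero mean, with $\psi$ and $\vartheta$ odd in $z$, and with wave vectors in a lattice $h_1\mathbb Z\times h_2\mathbb Z$. They solve the original problem whenever $h_1\in(2\pi/\Gamma\ell)\mathbb N$ and $h_2\in(\pi/\ell)\mathbb N$. These grids become arbitrarily fine as $r\to\infty$. It therefore suffices to construct the solutions for **one $\kappa$ and a nonempty open set of $(h_1,h_2)$**, with $T$ fixed. The stated scalings then follow.

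Let $K=(q,n)$ and $s=|K|$. The Fourier modes satisfy

$$\dot U_K=\mathsf L_KU_K+\mathsf N_K,\qquad |\mathsf N_K|\le s\sum_{K'}|U_{K'}||U_{K-K'}|.\tag{4}$$

The $2\times2$ matrix $\mathsf L_K$ is Hermitian, with trace $-(1+P)s^2$ and determinant $P(s^4-\kappa^2q^2/s^2)$. Its norm is at most $C(s^2+\kappa|q|/s)$. Hence both eigenvalues have modulus at least $csD(K)$, where

$$D(K)=\big|s-\kappa|q|/s^2\big| .$$

Write $\|\cdot\|$ for the supremum over $t\in\mathbb R$. If $D(K)>0$ and $g$ is bounded, then $\dot W=\mathsf L_KW+g$ has exactly one bounded solution, and

$$\|W\|\le \frac{C\|g\|}{sD(K)}.\tag{5}$$

For $\kappa=1$ the neutral curve is $\mathcal C=\{s^3=|q|\}$. It has two lobes that meet at the origin. On it we write $q=p^3$, so that $s=|p|$. The larger eigenvalue $\lambda(K)$ of $\mathsf L_K$ vanishes on $\mathcal C\setminus\{0\}$ with nonzero gradient.

**Lemma 1.** *There are $K_0,\dots,K_4\in\mathcal C$, with distinct $q_j>0$, with $n_j\ne0$ and with $K_0=K_1+K_2=K_3+K_4$, that have the following properties. Put*

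$$\mathcal A=\{(\pm q_j,\pm n_j)\},\qquad \mathcal Z=\mathcal C\cap(\mathcal C+\mathcal A),\qquad d(K)=\min\{1,\operatorname{dist}(K,\mathcal Z)\}.$$

*(a) Up to rearrangement and reflection, these are the only two triads in $\mathcal A$.*

*(b) The set $\mathcal Z$ is finite, and for $K\in\mathbb R^2$ and $K_a\in\mathcal A$,*

$$\operatorname{dist}(K,\mathcal C)+\operatorname{dist}(K+K_a,\mathcal C)\ge c\,d(K).\tag{6}$$

*(c) There is $c_0>0$ such that the following holds for all small $h$ and all vectors $\mathbf d_0,\mathbf d_1,\mathbf d_3$ of length at most $1/10$. Some lattice with $h_1,h_2\sim h$ contains points $K_j+h\mathbf d_j+O(h^{1+c_0})$ for $j=0,1,3$, and has distance at least $h/3$ from $\mathcal Z\setminus(\mathcal A\cup\{0\})$.*

*Proof.* We first count the decompositions $K=K'+K''$ among nonzero points of $\mathcal C$. Put $S=(p'+p'')/p$ and $M=p'p''/p^2$. From $p^3=p'^3+p''^3$ we get $M=(S^3-1)/3S$, and reality of $p',p''$ gives $0<S^3\le4$. Also $2K'\cdot K''=p^2(1-S^2+2M)$.

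The square of $K'\times K''$ equals both $|K'|^2|K''|^2-(K'\cdot K'')^2$ and $|q''K'-q'K''|^2$. This gives

$$\tfrac14p^4(S^2-1)(4M+1-S^2)=p^8M^2(S-M),$$

or equivalently

$$1-p^4=\frac{4-S^3}{4(1+3S^2-S^3)}\Big(1-\frac{3S^2}{1+S+S^2}\Big)^2.\tag{7}$$

If $n\neq0$, then $S$ determines the unordered decomposition, because $n'-n''=(n'^2-n''^2)/n$.

The right side of (7) decreases on $[0,1]$ and is at most $1/4$ on $[1,4^{1/3}]$. Its only zeros there are a double zero at $1$ and a simple zero at $4^{1/3}$. So a point with $p^4<3/4$ has at most one decomposition. A point near the tip $(1,0)$, with $n\ne0$, has at most three.

Near the tip, $\mathcal C$ consists of the points $K(\nu)=(Q(\nu),\nu)$, where $Q=1-\frac34\nu^2+\cdots$ is even and analytic. Near the origin it consists of two analytic arcs $q=\pm q_o(n)$, where $q_o=n^3+\cdots$. Its upper arc $n_+(q)=(q^{2/3}-q^2)^{1/2}$ has $n_+'(1/2)\ne0$.

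Define analytic functions $\alpha(\nu)$ and $f(\nu)$ by

$$n_+(\alpha)-n_+(Q(\nu)-\alpha)=\nu,\qquad Q(\nu)-Q(f)=q_o(\nu+f).$$

The implicit function theorem applies, in the second case after division by $\nu+f$. It gives $\alpha(0)=1/2$, $\alpha'(0)\ne0$ and $f=\nu+\frac{16}3\nu^2+\cdots$. For small $\nu>0$, the three decompositions of $K(\nu)$ are therefore those containing

$$(\alpha,n_+(\alpha)),\qquad K(-f(\nu)),\qquad K(-f^{-1}(\nu)).$$

Take $K_0=K(\nu)$, $K_1=(\alpha,n_+(\alpha))$ and $K_3=K(-f(\nu))$. The points $K_1,K_2,K_4$ have $p^4<3/4$, so they belong to no further triad. The point $K_0$ has one further decomposition, and $K_3$ has two. Up to sign, these three contain points with the coordinates

$$n=f^{-1}(\nu),\qquad q=\alpha(f(\nu)),\qquad q=Q(f(f(\nu))).$$

The set $\mathcal Z$ consists of $0$, of $\mathcal A$, and of the members of these three decompositions with their reflections.

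Consider the slopes $dq/dn$ of $\mathcal C$ at the members of any of these triads. They are either $O(\nu)$ and $\pm1/n_+'(1/2)+O(\nu)$, or $O(\nu^2)$ and $\pm\frac32\nu+O(\nu^2)$. In each case the three slopes are distinct. The slope is zero at the origin and nonzero on $\mathcal A$. Thus $\mathcal C$ and $\mathcal C-K_a$ always meet transversally, which proves (b).

It remains to choose $\nu$. Consider the two lists

$$(Q,\ \alpha,\ Q\circ f;\ \alpha\circ f,\ Q\circ f\circ f),\qquad(\nu,\ n_+\circ\alpha,\ -f;\ f^{-1}).$$

The operation $\Delta g=g\circ f-g$ raises a positive order of vanishing at $\nu=0$ by exactly one. Hence $Q,\ \alpha-Q/2,\ \Delta\alpha,\ \Delta Q,\ \Delta^2Q$ have orders $0,1,2,3,4$. Likewise $n_+\circ\alpha,\ \nu,\ \Delta\nu,\ \Delta(\nu-f^{-1})$ have orders $0,1,2,3$.

Every unit linear combination of either list therefore has a derivative of order at most four whose modulus exceeds $c$ on a fixed interval near $0$. On that interval, the set where the combination has modulus below $x$ has measure $O(x^{1/4})$ [14]. By the Borel-Cantelli lemma, both lists are Diophantine for almost every small $\nu$. Fix such a $\nu$. Rational independence gives (a).

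We use the following known fact [15]. If $|\mathbf m\cdot\boldsymbol\omega|\ge c|\mathbf m|^{-\tau}$ for all nonzero integer vectors $\mathbf m$, then every orbit segment of $t\boldsymbol\omega$ of duration $Cx^{-\tau}$ is $x$-dense in the torus.

So we can choose $1/h_1$ and $1/h_2$ in $[1/h,\,1/h+h^{-1/2}]$ to prescribe the first list divided by $h_1$ and the second divided by $h_2$, modulo 1, to accuracy $O(h^{c_0})$. Before the semicolons we prescribe the components of $-\mathbf d_j$. After them we prescribe $1/2$. This proves (c). ∎

Next we compute the interaction of these modes. A neutral eigenvector has $\psi_K=A_K$ and $\vartheta_K=i\sqrt P\,pA_K$. A pair with $K=K'+K''$ contributes $(K'\times K'')(p''^2-p'^2)\psi_{K'}\psi_{K''}$ to $s^2\dot\psi_K$. It contributes $(K'\times K'')(\psi_{K'}\vartheta_{K''}-\psi_{K''}\vartheta_{K'})$ to $\dot\vartheta_K$. Orthogonal projection in the norm $s^2|\psi|^2+|\vartheta|^2$ gives the contribution

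$$\frac{(K'\times K'')(p''-p')(p'+p''+Pp)}{(1+P)p^2}\,A_{K'}A_{K''}\tag{8}$$

to $\dot A_K$. For the modes $K_0,K_1,K_2$, the numerators are $K_1\times K_2$ times, respectively,

$$(p_2-p_1)(p_1+p_2+Pp_0),\quad(p_0+p_2)(p_0-p_2+Pp_1),\quad-(p_0+p_1)(p_0-p_1+Pp_2).$$

Distinct nonzero points of one lobe are not parallel, and $p_0>p_1,p_2>0$. So for **every** $P$ the first coefficient is nonzero and the other two have opposite signs. The second triad has the same property.

After multiplying the amplitudes at $K_1,\dots,K_4$ by real constants, we obtain

$$\dot A=\mu A+u_1v_1+u_2v_2,\qquad\dot u_j=m_ju_j+g_jA\bar v_j,\qquad\dot v_j=l_jv_j-g_jA\bar u_j,\tag{9}$$

for $j=1,2$, with fixed real $g_j\ne0$. Here $A=ae^{i\Phi}$ is the amplitude of the rolls. We treat the five real growth rates as free, and justify this in Lemma 5.

We now reduce (9) to

$$y''+y'=Zy,\qquad Z'=\delta-y^2,\tag{10}$$

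written as $X'=\mathcal F(X)$ with $X=(y,y',Z)$. This is a relative of the Shimizu-Morioka system [16]. Similar alternations of slow phases and bursts were analyzed asymptotically in [17,18].

Fix nonzero $\tau_1,\tau_2$ with

$$\tau_1^2\ne\tau_2^2,\qquad g_1^2\tau_1^2\ne g_2^2\tau_2^2,\qquad g_1^2\tau_1\ne g_2^2\tau_2.\tag{11}$$

These conditions restrict only the ratio $\tau_2/\tau_1$, so both numbers may be arbitrarily small.

**Lemma 2.** *There is $c_*\ne0$ with the following property. Fix $\delta,B>0$, and let $\gamma$ be small with the sign of $c_*$. There are growth rates, and smooth coordinates $X\in\mathbb R^3$, $V\in\mathbb R^4$, $\Phi$, $\arg u_1$, $\arg u_2$, in which (9) gives*

$$\gamma^{-1}\dot X=\mathcal F(X)+O(|\gamma|^{1/2}),\qquad\dot V=\mathsf MV+O(\gamma^3),\qquad\dot\Phi=(\gamma^3/c_*)^{1/2}\big(y+O(\gamma)\big)\tag{12}$$

*for $|X|\le B$ and $|V|\le|\gamma|^{5/2}$. The matrix $\mathsf M$ is hyperbolic uniformly in $\gamma$. In this region $a=1+O(\gamma)$ and $|u_j|+|v_j|\le C|\tau_1|^{1/2}$, where $C$ stays bounded as $\tau_1,\tau_2\to0$ with fixed ratio.*

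*Proof.* Put $w_j=g_jA\bar v_j/u_j$ and $I_j=|u_j|^2/(g_ja^2)$. Then $\Lambda=\dot A/A=\mu+I_1\bar w_1+I_2\bar w_2$, and

$$
\begin{gathered}
\dot a=a\operatorname{Re}\Lambda,\qquad\dot I_j=2I_j(m_j+\operatorname{Re}w_j-\operatorname{Re}\Lambda),\\
\dot w_j=(\Lambda+l_j-m_j-w_j)w_j-g_j^2a^2 .
\end{gathered}
$$

Choose $m_j+l_j=\tau_j$, $m_jl_j=-g_j^2$ and $\mu=-\tau_1-\tau_2-\gamma$. There is then a line of steady states, parametrized by $\tilde Z$:

$$a=1,\quad w_j=-m_j,\quad I_j=-\frac{x_j}{m_j},\quad x_j=\frac{\tau_j^2+\gamma\tau_j-\tilde Z}{\tau_j-\tau_{3-j}}.$$

Either sign of $m_j$ is available. We take the one for which $g_jI_j>0$ at $\gamma=\tilde Z=0$. Since $x_j=O(\tau_1)$, the bound on $u_j$ and $v_j$ holds nearby.

The imaginary parts $\beta_j=\operatorname{Im}w_j/m_j$ obey a linear system whose coefficients depend on $E=(a,I_1,I_2,\operatorname{Re}w_1,\operatorname{Re}w_2)$. When $E$ lies on the line, it reads

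$$\dot\beta_j=\tau_j\beta_j-\tilde y,\qquad\tilde y=x_1\beta_1+x_2\beta_2=\dot\Phi .$$

Its characteristic polynomial is $\lambda^2+\gamma\lambda-\tilde Z$. At $\gamma=\tilde Z=0$ the matrix is nonzero and nilpotent, and on its kernel $\beta_j=\tilde y/\tau_j$. Hence $\tilde y$ and $\tilde y_1=\sum x_j(\tau_j\beta_j-\tilde y)$ are coordinates for $\beta$.

The linearized eigenvalue equations for $E$ are

$$
\begin{gathered}
\lambda\,da=d\Lambda=\sum(I_j\,dw_j-m_j\,dI_j),\qquad\lambda\,dI_j=2I_j(dw_j-d\Lambda),\\
(\lambda-\tau_j)\,dw_j=-m_j\,d\Lambda-2g_j^2\,da .
\end{gathered}
$$

At $\gamma=\tilde Z=0$ their characteristic polynomial is

$$\lambda\big[\lambda^4+4g_1^2x_1(\lambda-\tau_2)+4g_2^2x_2(\lambda-\tau_1)\big].$$

By (11), the linear and constant coefficients in the bracket are nonzero. So the bracket has no root on the imaginary axis. Write $E=E(\tilde Z)+V$, with $V$ in the hyperbolic subspace at $\tilde Z=0$.

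The variables $\beta$ enter $\dot E$ only through the terms $\operatorname{Im}w_j(\operatorname{Im}w_j-\dot\Phi)$ in $\operatorname{Re}\dot w_j$. On the kernel found above, these terms equal $g_j^2\tilde y^2/\tau_j^2$.

A forcing $(F_1,F_2)$ of these two equations lies in the range of the linearization exactly when $F_1/g_1^2=F_2/g_2^2$. Indeed, the other three rows force $d\Lambda=dw_j=0$. Its contribution to $\dot{\tilde Z}$ is therefore a nonzero multiple of $F_1/g_1^2-F_2/g_2^2$. Since $\tau_1^2\ne\tau_2^2$, the quadratic terms contribute $-c_*\tilde y^2$ with $c_*\ne0$. For the same reason, a suitable change of order $\gamma^3$ in $l_1$ contributes $\gamma^3\delta$. We make this change.

Now set $\tilde Z=\gamma^2Z$ and $(\tilde y,\tilde y_1)=(\gamma^3/c_*)^{1/2}(y,\gamma y')$. The unforced field of $E$ vanishes on the line, so its nonlinear part is $O(|V|^2+|V||\tilde Z|)$. Hence $\dot V=\mathsf MV+O(\gamma^3)$, and

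$$\dot{\tilde Z}=\gamma^3\delta-c_*\tilde y^2+O(\gamma^4),\qquad\dot{\tilde y}=\tilde y_1+O(\gamma^4),\qquad\dot{\tilde y}_1=\tilde Z\tilde y-\gamma\tilde y_1+O(\gamma^4).$$

Also $\dot\Phi=\tilde y+O(\gamma^4)$. This is (12). ∎

Thus $y$ measures the speed of the rolls. For $\delta=0$, the equilibrium $(0,0,b)$ of (10), with $b>0$, has a one-dimensional unstable manifold. We call the branch that leaves with $y>0$ the *burst* from $b$.

**Lemma 3.** *For $b\ge1$ the burst converges exponentially to a point $(0,0,-G(b))$, and*

$$b<G(b)\le Cb^{7/5},\qquad J(b):=\int_{-\infty}^\infty y\,dt>0 .$$

*Proof.* Put $H=-Z$, so that $H'=y^2$. The function $y$ increases until it reaches a first maximum, at which $H>0$. Until then $\zeta=y'/y$ satisfies $\zeta'=Z-\zeta-\zeta^2$, so $\zeta\le\sqrt b$ and $d(y^2)/dH\le2\sqrt b$. For $H>0$ the quantity $y^2+y'^2/H$ is nonincreasing. Thus $y$ is bounded, and $y^2\le4b^{3/2}$ while $H\le b$.

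Differentiation verifies

$$(y+y')^2+Hy^2+H^2=b^2+\int_{-b}^Hy^2\,dH.\tag{13}$$

So $H$ has a finite positive limit $G$, and $y$ then decays exponentially. Equation (13) gives $G>b$.

The energy $\mathcal E=y'^2+Hy^2$ satisfies $\mathcal E'=y^4-2y'^2$. Hence $\mathcal E\le8b^{5/2}$ at $H=b$, and $\mathcal E/H\le8b^{3/2}$ afterwards. For $H\ge b$, the function $\Theta=y^3y'+y^4/4$ therefore satisfies $|\Theta|\le Cb^3H^{1/2}$. Moreover,

$$(\mathcal EH^{-3/4})'=-H^{-7/4}\big(\Theta'/4+2Hy'^2\big).$$

Drop the last term and integrate by parts from $H=b$. This gives $\mathcal EH^{-3/4}\le Cb^{7/4}$, so $y^2\le Cb^{7/4}H^{-1/4}$. By (13), $G^2\le9b^{5/2}+Cb^{7/4}G^{3/4}$. The upper bound follows.

For the sign of $J$ we use Makai's comparison argument [19]. The function $Y=e^{t/2}y$ solves $Y''+(H-\frac14)Y=0$ with $H$ increasing. At a zero $t_0$, Sturm comparison gives $|Y(t_0+t)|\le|Y(t_0-t)|$ throughout the next lobe, which is no longer than the preceding one. The areas of successive lobes of $y$ thus decrease strictly, and their alternating sum is positive. ∎

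We next join bursts with prescribed signs. The argument is a fixed-point form of the method of covering relations [20]. It allows a small forcing that depends on the past and future of the solution, as the neglected modes will.

Spaces of paths carry the topology of locally uniform convergence. Let $\mathcal X_B$ be the set of paths $\mathbb R\to\mathbb R^3$ whose supremum and Lipschitz constant are at most $B$.

**Lemma 4.** *For every $\eta'\in(0,1)$ there are $\delta,B,\rho,T_*,J_*>0$ with the following property. Let $\mathcal W$ be a nonempty compact convex subset of a locally convex space. Let $\mathcal G:\mathcal X_B\times\mathcal W\to\mathcal W$ and $\mathcal R:\mathcal X_B\times\mathcal W\to C(\mathbb R,\mathbb R^3)$ be continuous, with $\|\mathcal R\|\le\rho$. Then for any signs $(\varsigma_i)_{i\in\mathbb Z}$ there are $X$, $W$ and times $t_i$ such that*

$$X'=\mathcal F(X)+\mathcal R(X,W),\qquad W=\mathcal G(X,W),$$

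$$|t_{i+1}-t_i-T_*|\le\eta'T_*,\qquad\Big|\int_{t_i}^{t_{i+1}}y\,dt-\varsigma_iJ_*\Big|\le\eta'J_* .$$

*Proof.* Let $b_1<b_2\le b_1+1$ be large. A *segment* is a solution of (10) that starts from $(\delta^2,\delta^2\zeta_0,b)$, with $b\in[b_1,b_2]$ and $\zeta_0\in[0,b_2]$. For $t>\delta^{-1/2}$ we replace $y^2$ in its equation by $\min(y^2,4\delta^4)$.

Given a target $b'\in[b_1,b_2]$, let $t^\circ$ and $t^\bullet$ be the times after $\delta^{-1/2}$ at which $Z=0$ and $Z=b'$. We establish four facts as $\delta\to0$.

(i) *We have $Z(\delta^{-1/2})\to-G(b)$ and $\int_0^{\delta^{-1/2}}y\,dt\to J(b)$. Also $|y|+|y'|=o(\delta^2)$ on $[\delta^{-1/2},t^\circ]$.*

While $y$ is small, the Riccati equation keeps $\zeta=y'/y$ in $[0,b_2]$, and above $1/2$ after unit time. So $y$ reaches a small fixed value in time $O(\log(1/\delta))$. During this time $\int_0^ty=O(y(t))$ and $Z-b=O(y^2)+o(1)$. After a time shift, every limit of these solutions tends exponentially to $(0,0,b)$ as $t\to-\infty$. It is therefore the burst from $b$.

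For the tail, we use

$$\big(y'^2+yy'+(H+\tfrac12)y^2\big)'=-y'^2-(H-H')y^2 .$$

This quadratic form is positive definite for $H\ge0$. Once it is small, it decays exponentially while $H\ge1$. It does not increase on $[\delta^{-1/2},t^\circ]$. This proves (i).

The same argument applies along any convergent sequence of initial values $b$. So the convergence is uniform, and $G$ and $J$ are continuous. It also follows that $\delta t^\circ\to G(b)$ and $\delta t^\bullet\to G(b)+b'$.

(ii) *Let $\phi$ be the continuously followed argument of $y-iy'$ at $t^\circ$. Then $\delta\phi\to\frac23(G(b)-\frac14)^{3/2}$.*

Indeed, $\phi$ is $\pi$ times the number of zeros of $y$, up to a bounded error. Sturm comparison counts these zeros, since $Y''+(H-\frac14)Y=0$ and $H'=-\delta(1+o(1))$ after time $\delta^{-1/2}$.

(iii) *If $y'(t^\circ)=0$, then $y(t^\bullet)$ has the sign of $y(t^\circ)$, and $|y(t^\bullet)|\ge3\delta^2$.*

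For $H\ge0$, the logarithmic derivative of $y'^2+(H+1)y^2$ is at least $-3$. Starting within the burst and using Lemma 3, we get $|y(t^\circ)|\ge\exp(-Cb^{7/5}/\delta)$. After $t^\circ$, $|y|$ increases. Once $Z\ge b/2$, the Riccati equation gives $\zeta\ge\sqrt b/2$ within a bounded time. This lasts for a time of at least $b/3\delta$. The gain $\exp(b^{3/2}/6\delta)$ exceeds the loss when $b_1$ is large.

(iv) *If $\frac12\delta^2\le|y(t^\bullet)|\le\frac32\delta^2$, then $|y|\le\frac32\delta^2$ on $[\delta^{-1/2},t^\bullet]$, and $\zeta(t^\bullet)\in[\frac13,b_2-1]$.*

The first claim follows from (i) and the maximum principle on $[t^\circ,t^\bullet]$, where $Z\ge0$. For the second, split $y$ into two solutions of its linear equation, one vanishing at $t^\bullet$ and the other at $t^\circ$. The first is $o(\delta^2)$, together with its derivative. The logarithmic derivative of the second lies in $[\frac12,\sqrt{b_2}+1]$ at $t^\bullet$, by the Riccati equation.

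Since $G$ is continuous and unbounded, we can choose $b_1<b_2$ with $G(b_1)<G(b_2)$, and so close that $b$, $G$ and $J$ have relative variation below $\eta'/4$ on $[b_1,b_2]$. Put $J_*=J(b_1)$ and $T_*=(G(b_1)+b_1)/\delta$. Fix $\delta$ small. By (ii), there is an integer $m$ such that $\phi<2m\pi$ whenever $b=b_1$, and $\phi>(2m+1)\pi$ whenever $b=b_2$.

Now add a forcing of size at most $\rho$. For small $\rho$, forced segments are as close to unforced ones on $[0,2T_*]$ as we wish. We keep $\phi$ for the angle of the unforced segment and define a shooting function $\Psi$:

- If $\phi\le2m\pi$, then $\Psi=2$.
- If $\phi\ge(2m+1)\pi$, then $\Psi=-2$.
- Otherwise $\Psi$ is the forced value of $y(t^\bullet)/\delta^2$, truncated to $[-2,2]$.

By (iii), $\Psi$ is continuous.

Take as unknowns $X\in\mathcal X_B$, $W\in\mathcal W$, and sequences $b^{(i)}\in[b_1,b_2]$, $\zeta^{(i)}\in[0,b_2]$ and $t_i$, with $t_0=0$ and $|t_{i+1}-t_i-T_*|\le\eta'T_*$. They range over a compact convex set.

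At each time $t_i$, start a segment from $(\varsigma_i\delta^2,\varsigma_i\delta^2\zeta^{(i)},b^{(i)})$, with target $b^{(i+1)}$ and forcing $\mathcal R(X,W)$. Let $\Psi_i$ be its shooting function, computed from $\varsigma_iy$. Update the unknowns as follows:

- Replace $b^{(i)}$ by $b^{(i)}+\Psi_i-\varsigma_i\varsigma_{i+1}$, truncated to $[b_1,b_2]$.
- Replace $\zeta^{(i+1)}$ by $\varsigma_{i+1}\delta^{-2}$ times the second component of the segment at $t^\bullet$, truncated to $[0,b_2]$.
- Replace $t_{i+1}-t_i$ by $t^\bullet$, and $W$ by $\mathcal G(X,W)$.
- Replace $X$ on the old interval $[t_i,t_{i+1}]$ by the segment, plus the multiple of $t-t_i$ that makes it end at the next starting point.

For $B$ large, this is a continuous map of the set into itself. The Schauder-Tychonoff theorem gives a fixed point.

At that point $b^{(i)}$ cannot equal $b_1$ or $b_2$, where $\Psi_i$ is $2$ and $-2$ respectively. Hence $\Psi_i=\varsigma_i\varsigma_{i+1}$. By (iv), neither the cutoff of $y^2$ nor the truncation of $\zeta^{(i+1)}$ is active. The segments thus join exactly, and $X$ solves the forced equation. The estimate of $\int y$ follows from (i), since the slow phase contributes only $O(\delta)$. ∎

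We now return to the full equations. Many other lattice points lie near $\mathcal C$, and they may evolve more slowly than the five chosen modes. We therefore do not use a center manifold. Instead we arrange that two coupled modes never both have very small divisors, an idea familiar from [21].

**Lemma 5.** *Fix five real numbers $\lambda_j$ and a tolerance $\eta_1>0$. For small $h$, put $L=\log(1/h)$ and $\varepsilon=hL^{-3}$. There are $\kappa=1+O(\varepsilon)$ and a nonempty open set of lattices containing points $\tilde K_j=K_j+O(\varepsilon)$. These points satisfy the two triad relations, and $|\lambda(\tilde K_j)/\varepsilon-\lambda_j|\le\eta_1$.*

*Call these points and their reflections active, and all other nonzero lattice points passive. Call a passive sum of at most four active vectors resonant if the corresponding sum from $\mathcal A$ lies on $\mathcal C$. Then, with $c$ independent of $h$:*

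*(a) Every passive $K$ has $D(K)\ge cL\varepsilon^2$. If passive $K,K'$ differ by an active vector, then $D(K)D(K')\ge cL\varepsilon^2$.*

*(b) A passive sum of at most four active vectors has $D\ge c\varepsilon$ if it is resonant, and $D\ge c$ otherwise. No sum of two is resonant, and no two resonant vectors differ by an active vector.*

*Proof.* The gradients of $\lambda$ at $K_1,K_2$ are independent, as are those at $K_3,K_4$. Displacements of order $\varepsilon$ in $K_0,K_1,K_3$ can thus produce any five growth rates $\varepsilon\lambda_j$. Lemma 1(c) realizes these displacements up to $o(\varepsilon)$. It also gives $d(K)\ge ch$ for passive $K$. The tolerance is met for all $\kappa\in[1,1+c_1\varepsilon]$ if $c_1$ is small.

Let $D_1$ be the value of $D$ at $\kappa=1$. Then

$$D_1(K)\ge c\min\{1,\operatorname{dist}(K,\mathcal C)\},\qquad|D-D_1|\le C\varepsilon(1+D_1).\tag{14}$$

Near the origin, the first inequality follows from $\partial_q(s^3-q)\approx-1$.

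We discard those $\kappa$ for which $D(K)<L\varepsilon^2/d(K)$ at some passive $K$. Such a $K$ has $D_1=O(\varepsilon)$. It thus lies within $O(\varepsilon)$ of $\mathcal C$, and $|q|\asymp s^3$ because $s\ge ch$. It excludes an interval of length at most $CL\varepsilon^2/(s\,d(K))$. We sum these lengths over the dyadic ranges $x\le d(K)<2x$.

- Away from the origin, each of the $O(L)$ ranges contains $O(x/h)$ such points. Their total contribution is $O(L^2\varepsilon^2/h)$.
- Near the origin, $d=s$ and $0<|q|\le Cx^3$, so only $O(x^3/h)$ columns of the lattice occur. In each column, $D_1=O(\varepsilon)$ confines $|n|$ to an interval of length $O(\varepsilon)$. The range contributes $O(xL\varepsilon^2/h)$, which is summable.

The discarded measure is therefore $O(\varepsilon/L)$.

For any remaining $\kappa$, let passive $K,K'$ differ by an active vector, with $D(K)\le D(K')$. By (6) and (14), $D(K')\ge c\,d(K)$. This proves (a).

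There is a bounded number of sums in (b). Requiring $D\ge c\varepsilon$ for the resonant ones discards measure $O(c\varepsilon)$, so some $\kappa$ survives if $c$ is small. The nonresonant sums converge to points off $\mathcal C$. A failure of either of the last two assertions would put a passive point within $O(\varepsilon)$ of $\mathcal Z$, contrary to $d\ge ch$.

Finally, $D\to\infty$ as $|K|\to\infty$. Only finitely many inequalities therefore matter, and they persist with smaller $c$ for nearby $(h_1,h_2)$. ∎

*Proof of the Theorem.* Write $U=U^a+W$. Here $U^a$ is the projection onto the nearly neutral eigenvectors at the active points. Its amplitudes are $\varepsilon$ times those in (9), with the constant factors restored, evaluated at time $\varepsilon t$. Suppose that they lie in the region of Lemma 2. At an active point $W_K$ is strongly damped, and we put $D(K)=1$ there.

Let $W^+$ be the bounded solution of the $W$-part of (4), with the nonlinear term evaluated at $U^a+W$. Let $\mathcal S_1$ be the set of nonzero sums of two active vectors. It contains all active vectors. By (5),

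$$\|W_K^+\|\le\frac C{D(K)}\Big[\varepsilon^2\mathbf 1_{\mathcal S_1}(K)+\varepsilon\!\!\sum_{K-K'\text{ active}}\!\!\|W_{K'}\|+\sum_{K'}\|W_{K'}\|\|W_{K-K'}\|\Big].\tag{15}$$

Let $\mathcal S_2$ be the set of resonant sums of three active vectors, and let $\mathcal S_3$ contain the remaining nonzero lattice points. We claim that $W\mapsto W^+$ preserves the bounds

$$\max_{\mathcal S_1}\|W_K\|\le C_1\varepsilon^2,\qquad\max_{\mathcal S_2}\|W_K\|\le C_2\varepsilon^2,\qquad\sum_{\mathcal S_3}D(K)^{1/2}\|W_K\|\le C_3\varepsilon^3.\tag{16}$$

By Lemma 5(a), these bounds imply $\sum_{\mathcal S_3}\|W_K\|=o(\varepsilon^2)$ and $\sum\|W_K\|=O(\varepsilon^2)$. Call two points neighbors if they differ by an active vector.

- On $\mathcal S_1$ we have $D\ge c$, so $\|W_K^+\|\le(C+o(1))\varepsilon^2$.
- On $\mathcal S_2$ we have $D\ge c\varepsilon$, and no neighbor lies in $\mathcal S_2$. So $\|W_K^+\|\le(CC_1+o(1))\varepsilon^2$.
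- In $\mathcal S_3$, the neighbors of $\mathcal S_1\cup\mathcal S_2$ have $D\ge c$, by Lemma 5(b). These couplings contribute at most $C(C_1+C_2)\varepsilon^3$ to the weighted sum. By Lemma 5(a), couplings within $\mathcal S_3$ contribute $O(L^{-1/2}\varepsilon^3)$, and so does the last term of (15).

Choosing $C_1,C_2,C_3$ in turn, and then $h$ small, proves the claim. By Lemma 1(a), (8) and (16), the equations for the active amplitudes are (9) with a remainder of size at most $C\eta_1+O(\varepsilon)$. Here $C$ does not depend on $\eta_1$.

We choose the constants in the following order:

1. Take $\tau_1,\tau_2$ and $\eta'$ small, in terms of $\eta$ and $P$.
2. Take $\delta,B,\rho,T_*,J_*$ from Lemma 4.
3. Take $|\gamma|$ small. This fixes the growth rates in Lemma 2.
4. Take $\eta_1$ small, and then $h$ small, in Lemma 5.

With these choices, (12) remains valid when the remainder is included, and the error in its first equation is below $\rho$.

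Apply Lemma 4 with time variable $\gamma\varepsilon t$. Its auxiliary unknown consists of a path $V$ with $\|V\|\le|\gamma|^{5/2}$, three phases that vanish at $t=0$, and paths $W_K$ that satisfy (16), reality and oddness in $z$. The map $\mathcal G$ takes the bounded solution of the $V$-equation with its error term given, integrates the phase equations from $0$, and sends $W$ to $W^+$. The new $V$ is $O(\gamma^3)$, so all bounds are preserved.

The equations bound the time derivative of each output component. We impose these bounds as Lipschitz conditions on the inputs. The resulting set is convex, and it is compact in the product topology. The maps are continuous, because each Green's function decays exponentially and the weight in (16) controls the Fourier tails uniformly.

Lemma 4 now gives a solution of (4) for every sequence of signs. For large $K$, (5) gives

$$|K|\,\|U_K\|\le C\sum_{K'}\|U_{K'}\|\|U_{K-K'}\| .$$

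By induction, $\sum|K|^m\|U_K\|<\infty$ for every $m$, uniformly in the sequence. So the solution is smooth.

Let $U_0$ be the roll with $A=1$, and put $\xi=-\Phi/\tilde q_0$. Lemma 2 and (16) give (2).

By (12), the $i$th burst changes $\Phi$ by $\varsigma_i\Phi_*(1+O(\eta'))$, where $\Phi_*=(\gamma/c_*)^{1/2}J_*$ is small. It lasts a time $T_*(1+O(\eta'))/(\varepsilon|\gamma|)$. Within one burst, $\Phi$ varies by $O(|\gamma|^{1/2})$. If $\gamma<0$ the bursts occur in reverse order, and we relabel them.

Group the bursts into blocks of $\lfloor\pi/\Phi_*\rfloor$. In block $j$, choose the signs so that the sum of the first $i$ is always within 1 of $-\sigma_ji$. Let $T_j$ be the start of that block, and put $T=\lfloor\pi/\Phi_*\rfloor T_*/(\varepsilon|\gamma|)$. The bound on $T_{j+1}-T_j$ and the estimate (3) follow. ∎

The physical mechanism can be read from the proof. The variable $Z$ measures how the two triads share their exchange of energy with the rolls. A small detuning makes this share drift until the reflection-symmetric state becomes unstable. The imaginary parts of the amplitudes then grow and move the rolls, which restores the share. The phase of the ensuing damped oscillation decides the direction of the next move. This agrees with the role assigned to the real and imaginary parts of the modes in [2].

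Since $U_0(x\pm\pi/k,z)=-U_0(x,z)$, a step with $\sigma_j=\pm1$ reverses the whole flow, up to a relative error $O(\eta)$. A step with $\sigma_j=0$ leaves the rolls jittering in place. Thus every sequence of reversals and jitters occurs. Alternating runs of $+1$ and $-1$ of rapidly increasing length give

$$\liminf_{t\to\infty}\xi(t)/t<0<\limsup_{t\to\infty}\xi(t)/t,$$

so the rolls need not have a mean speed.

The lateral motion also has positive entropy. Take $\eta\le1/100$, and use alternating runs of length one or two. By (3), the run lengths can be read from the successive swings of any function within $\pi/20k$ of $\xi$. Since $-k\xi$ is the phase of a Fourier mode bounded away from zero, we obtain $2^m$ solutions that are uniformly separated within time $3(m+1)T$. Their orbit closure is compact, and its topological entropy is at least $(\log2)/3T\asymp r^{1/2}$.

These flows also solve the three-dimensional equations in a periodic layer, as fields independent of the third coordinate.

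Our solutions are not those seen in the simulations of [2]. They lie close to the unstable conduction state, and $N$ is large. The threshold $r_0$ is not explicit, and the errors in (3) may accumulate from step to step. We do not prove that an attractor of single-layer traveling rolls exists, and we do not treat *no-slip* plates.

In summary, chaotic traveling rolls exist in 2D free-slip convection for every Prandtl number and aspect ratio, at all sufficiently large Rayleigh numbers. Their shifts can occur in any order and in either direction. The result holds for all $P$ because the relative signs of the triad coefficients do not depend on $P$.

---

[1] E. Zienicke, N. Seehafer and F. Feudel, Phys. Rev. E **57**, 428 (1998).

[2] S. Paul, K. Kumar, M. K. Verma, D. Carati, A. K. De and V. Eswaran, arXiv:0704.3795.

[3] S. Paul, M. K. Verma, P. Wahi, S. K. Reddy and K. Kumar, arXiv:1005.5517.

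[4] P. Winchester, V. Dallas and P. D. Howell, arXiv:2010.15642.

[5] J. Cullen, M. Y. Vinograd and P. Clark di Leoni, arXiv:2609.04477.

[6] S. Vakulenko, *Strange attractors for Oberbeck-Boussinesq model*, J. Dyn. Differ. Equ. **33** (2021).

[7] D. Wilczak and P. Zgliczyński, J. Differ. Equ. **269**, 8509 (2020).

[8] M. Cadiot, arXiv:2612.09214.

[9] G. A. Gottwald and I. Melbourne, arXiv:1304.3668.

[10] J. Guckenheimer and A. Mahalov, Physica D **54**, 267 (1992).

[11] J. Porter and M. Silber, arXiv:nlin/0301015.

[12] F. Giuliani, M. Guardia, P. Martín and S. Pasquali, arXiv:2006.09309.

[13] I. Ovsyannikov, D. Turaev and S. Zelik, arXiv:1410.0825.

[14] A. S. Pyartli, Funct. Anal. Appl. **3**, 303 (1969).

[15] M. Berti, L. Biasco and P. Bolle, arXiv:math/0205307, Sec. 4; see also A. Bounemoura, arXiv:1506.06469.

[16] T. Shimizu and N. Morioka, Phys. Lett. A **76**, 201 (1980).

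[17] A. C. Fowler and M. J. McGuinness, Physica D **5**, 149 (1982).

[18] D. W. Hughes and M. R. E. Proctor, Nonlinearity **3**, 127 (1990).

[19] E. Makai, Acta Math. Acad. Sci. Hungar. **3**, 165 (1952).

[20] P. Zgliczyński and M. Gidea, J. Differ. Equ. **202**, 32 (2004).

[21] W. Craig and C. E. Wayne, Comm. Pure Appl. Math. **46**, 1409 (1993).
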